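\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\rr}{{\mathbb R}}
\newcommand{\rd}{{\mathbb R^d}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\Exp}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{{\langle #1,#2\rangle}}
\newcommand{\eqfd}{\stackrel{f.d.}{=}}
\newcommand{\dimH}{\dim_{\mathcal H}}
\newcommand{\dimB}{\overline{\dim}_{\mathcal B}\,}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\trace}{\operatorname{trace}}

\begin{document}
\sloppy
\title[Contours of Operator Scaling Gaussian Fields]{Contours of Operator Scaling Gaussian Fields and the Kondev--Henley Conjecture}
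\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A level set of the L\'evy fractional Brownian field of index $H$ on the plane has dimension $2-H$. Kondev and Henley conjectured in 1995 that a single contour, that is, a nontrivial connected component of a level set, has dimension $(3-H)/2$. We disprove this conjecture. At any fixed level, almost surely every contour has Hausdorff and upper box dimension
\[
2-H-(2+o(1))\frac{1-H}{|\log(1-H)|}\quad\text{as $H\to1$.}
\]
We also treat a class of operator scaling Gaussian fields on $\rd$. For every $H$, the boundary of a component of an excursion set has strictly smaller dimension than the level set. As $H$ tends to the smallest eigenvalue of the scaling matrix, the gap follows one of three laws, according as this eigenvalue has multiplicity one, two, or at least three.
\end{abstract}

\maketitle

\section{Introduction}

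Let $E$ be a $d\times d$ matrix whose eigenvalues have positive real parts. Bierm\'e, Meerschaert and Scheffler \cite{BMS} constructed real stable random fields with stationary increments that obey, for some $H>0$, the scaling law
\begin{equation}\label{scaling}
\{X(c^Ex)\}_{x\in\rd}\eqfd\{c^HX(x)\}_{x\in\rd},\qquad c>0 .
\end{equation}
These are the {\it operator scaling stable random fields} (OSSRFs). The basic Gaussian example, with $E=I$ and $0<H<1$, is the L\'evy fractional Brownian field, whose increments have variance proportional to $|x-y|^{2H}$. The H\"older exponents and the dimension of the graph of a Gaussian OSSRF were found in \cite{BMS}. Finer regularity results and extensions are given in \cite{BL,LWX,Sonmez}.

Such fields serve as models of aquifers, fracture surfaces and landscapes, where the objects of interest are often connected: a zone of high conductivity, a line of constant height, a coast. Fix a level $u$. An {\it island} is a connected component of $\{X>u\}$, and a {\it contour} is a connected component of $\{X=u\}$ with more than one point. For the L\'evy fractional Brownian field on the plane, which is Mandelbrot's model of the Earth's relief \cite{Mandelbrot}, the level set has dimension $2-H$; see \cite{Adler}, Chapter 8. The dimension $D$ of a single contour is a different quantity. Isichenko and Kalda \cite{IK} proposed $D=(10-3H)/7$. Kondev and Henley \cite{KH} used scaling arguments to obtain $D=2-x_l-H/2$, where $x_l$ is a loop correlation exponent. They conjectured that $x_l=1/2$ whatever the roughness, so that
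\begin{equation}\label{KH}
D=\frac{3-H}{2}\quad\text{for all $0<H<1$.}
\end{equation}
This formula agrees well with simulations and is used to measure the roughness of surfaces \cite{KH,KHS,RV}.

Little has been proved about contours. Kendall \cite{Kendall} showed for Brownian fields that a fixed point almost surely lies on no contour. For the Brownian sheet, Mountford \cite{Mountford} showed that the boundary of an island has smaller dimension than the level set, and Dalang and Mountford \cite{DM} computed that dimension. Their computation rests on the local resemblance of the sheet to a sum of two Brownian motions, which has no analogue here. For fractional Brownian fields we know of no rigorous bound beyond $1\le D\le2-H$.

Our aim is to determine the dimension of contours when $H$ is close to one, and thereby to show that \eqref{KH} is false. Write $\theta=1-H$. We prove that, almost surely, the Hausdorff and upper box dimensions of every contour at level $u$ are
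\begin{equation}\label{answer}
1+\theta-(2+o(1))\frac{\theta}{\log(1/\theta)}\quad\text{as $\theta\to0$,}
\end{equation}
whereas \eqref{KH} predicts $1+\theta/2$. The method applies to a class of Gaussian OSSRFs on $\rd$ with diagonal $E$, normalized to have smallest eigenvalue one. In the metric adapted to $E$ their level sets have dimension $\trace(E)-H$; see \cite{WX}. For every $H$, the dimension of the boundary of an island falls short of this value by a positive amount. If the smallest eigenvalue has multiplicity $k$, then as $\theta\to0$ the gap is
\[
(1+o(1))\theta\ \ (k=1),\qquad \frac{(2+o(1))\theta}{\log(1/\theta)}\ \ (k=2),\qquad \theta^{k/2+o(1)}\ \ (k\ge3).
\]

The reason is as follows. When one zooms in on a point, the rescaled slope of the field moves as a $k$-dimensional Ornstein--Uhlenbeck process of typical size $\theta^{-1/2}$, while the deviation from a linear function stays of order one. A point of the level set can be cut off from a large island only at scales where the slope is of order one as well. The gap is the rate at which the process reaches a bounded set. For $k=2$ this rate is $o(\theta)$, because planar Brownian motion does not hit points. Two of our tools are classical: cutting points off by small surfaces goes back to \cite{Kendall,Mountford}, and the random measures in the lower bound are positive martingales in the sense of Kahane \cite{Kahane}.

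Section 2 defines the fields and splits them into independent scales. Section 3 contains two estimates for the slope. The upper bound on the dimension is proved in Section 4. In Section 5 we construct many zeros that can be reached both through positive and through negative values. Section 6 shows that every island and every planar contour contains such zeros in its boundary. It ends with the main results, Theorem \ref{main} and Corollary \ref{levy}.

\section{Scale decomposition}

For the rest of the paper let $d\ge2$, $0<H<1$, and
\[
E=\diag(a_1,\dots,a_d),\qquad 1=a_1=\dots=a_k<a_{k+1}\le\dots\le a_d,
\]
where $k=d$ is allowed. Any diagonalizable matrix with positive eigenvalues takes this form after a change of basis and a division of $E$ and $H$ by the smallest eigenvalue. Put
\[
q=\trace(E),\qquad\theta=1-H,\qquad M=\log(1/\theta).
\]
Let $V_1=\rr^k\times\{0\}$. We write $x'$ for the component of $x$ in $V_1$, $\nabla'$ for the gradient along $V_1$, and $|\cdot|$ for the Euclidean norm. The function
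\[
\tau(x)=\max\bigl(|x'|,|x_{k+1}|^{1/a_{k+1}},\dots,|x_d|^{1/a_d}\bigr)
\]
satisfies $\tau(c^Ex)=c\tau(x)$, and $\tau(x-y)$ is a metric. Its closed balls $B(x,r)$ are convex, with volume proportional to $r^q$. We put $B(r)=B(0,r)$. The Hausdorff dimension $\dimH$ and the upper box dimension $\dimB$ always refer to this metric, which is the Euclidean one when $E=I$.

\begin{defi}\label{field}
Fix a nonzero function $g\in C_c^\infty(\rd)$ with $g\ge0$, and let $W$ be a white noise on $\rd\times\rr$. The field {\it generated by $g$} is
\[
X(x)=\int_\rr\int_\rd e^{-Hs}\bigl(g(e^{sE}x-y)-g(-y)\bigr)\,W(dy,ds).
\]
\end{defi}

\begin{remark}\label{class}
By Plancherel's formula, $\Exp(X(x)-X(y))^2$ is a constant multiple of $\int|e^{i\ip{x-y}{\omega}}-1|^2\psi(\omega)^{-2H-q}d\omega$, where
\[
\psi(\omega)^{-2H-q}=\int_\rr e^{-(2H+q)s}|\hat g(e^{-sE}\omega)|^2\,ds .
\]
The function $\psi$ is $E$-homogeneous, and it is continuous and positive away from the origin. Up to a constant factor, $X$ is therefore a harmonizable Gaussian OSSRF as in \cite{BMS}, Theorem 4.1. In particular it has stationary increments and satisfies \eqref{scaling}. If $E=I$ and $g$ is radial, then $\psi$ is a multiple of $|\omega|$ and $X$ is the L\'evy fractional Brownian field.
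\end{remark}

Composing $g$ with an invertible linear map of $V_1$ or with some $c^E$, or multiplying it by a constant, changes the law of $X$ only by a constant factor and a bi-Lipschitz change of variable. We may thus assume that $\int\nabla'g\,(\nabla'g)^t$ is the identity on $V_1$ and that $g$ is supported in $B(1/60)$. The letters $b,c,C$ denote positive constants that depend only on $E$, $g$ and a lower bound $H_0>0$ for $H$. In statements about $\theta\to0$ we take $H_0=1/2$. Constants written $C_*$ may also depend on $H$ and on the sets under discussion.

For $j\in\zz$ let
\[
Y_j(x)=\int_{j-1}^j\int_\rd e^{-H(s-j)}g(e^{(s-j)E}x-y)\,W(dy,ds).
\]
These are independent copies of a smooth stationary Gaussian field $Y$ with covariance
\[
K(x)=\int_{-1}^0e^{-2Hs}\int_\rd g(e^{sE}x-y)g(-y)\,dy\,ds .
\]
The function $K$ is even and nonnegative, and $K(x)=0$ for $\tau(x)\ge1/10$. Uniformly in $H$, each derivative of $K$ is bounded and $K\ge c$ near the origin. The restrictions of $Y$ to two sets at distance at least $1/10$ are independent. Also $\nabla'Y(0)$ is independent of $Y(0)$ and has law $N(0,\sigma^2I_k)$, where $\sigma^2=(1-e^{-2\theta})/(2\theta)$.

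For a smooth function $f$ put
\[
[f](y)=\frac{\max_{|\alpha|\le2}|\partial^\alpha f(y)|}{\log(e+\tau(y))},\qquad\|f\|_r=\sup_{B(r)}[f],\qquad\|f\|=\sup_{\rd}[f].
\]

\begin{lemma}\label{tails}
For $t\ge1$ and $r>0$,
\[
\Prob(\|Y\|>t)\le Ce^{-ct^2}\quad\text{and}\quad\Prob\Bigl(\sup_{\tau(y)>r}[Y](y)>1\Bigr)\le C/r .
\]
\end{lemma}

\begin{proof}
By the Sobolev embedding and Borell's inequality \cite{AT}, the $C^2$ norm of $Y$ on a unit cube has a Gaussian tail, uniformly in $H$. Hence $[Y]$ exceeds $t$ on the unit cube centered at $z\in\zz^d$ with probability at most $C\exp(-ct^2-c\log^2(e+\tau(z)))$. Sum over all cubes, or over those that meet $\{\tau>r\}$.
\end{proof}

Consequently $\|Y_j\|=O(1+|j|)$ almost surely, and the series
\begin{equation}\label{series}
X(x)=\sum_{j\in\zz}e^{-Hj}\bigl(Y_j(e^{jE}x)-Y_j(0)\bigr)
\end{equation}
converges locally uniformly. We use this continuous version. Since $\Exp(X(x)-X(y))^2\le C_*\tau(x-y)^{2H}$, Dudley's modulus of continuity \cite{AT} shows that almost surely, on each compact set and for all large $N$,
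\begin{equation}\label{modulus}
\tau(x-y)\le e^{-N}\quad\Longrightarrow\quad|X(x)-X(y)|\le Ne^{-HN}.
\end{equation}

\begin{lemma}\label{taylor}
For smooth $f$, $m\ge0$ and $0<r\le10$, the function
\[
f^{(m)}(z)=e^{Hm}\bigl(f(e^{-mE}z)-f(0)\bigr)-e^{-\theta m}\ip{\nabla'f(0)}{z'}
\]
satisfies $\|f^{(m)}\|_r\le Ce^{-bm}\|f\|_r$. Moreover
\[
\sup_{z\in B(r)}e^{-Hm}|f(e^{mE}z)|\le Ce^{-bm}\|f\|_{re^m}.
\]
\end{lemma}

\begin{proof}
We have $f^{(m)}(0)=0$ and $\nabla'f^{(m)}(z)=e^{-\theta m}(\nabla'f(e^{-mE}z)-\nabla'f(0))$, which is bounded by $Ce^{-m}\|f\|_r$ on $B(r)$. A derivative in a direction $i>k$ carries the factor $e^{(H-a_i)m}$, and a second derivative carries a factor at most $e^{(H-2)m}$. This proves the first bound. The second follows from $\log(e+re^m)\le C(1+m)$.
\end{proof}

Summing these bounds, we obtain for smooth $f_j$ and $z\in B(r)$, $r\le10$, that
\begin{multline}\label{flat}
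\Bigl|\sum_je^{H(n-j)}\bigl(f_j(e^{(j-n)E}z)-f_j(0)\bigr)-\sum_{j\le n}e^{-\theta(n-j)}\ip{\nabla'f_j(0)}{z'}\Bigr|\\
\le C\sum_je^{-b|j-n|}\|f_j\|_{r\max(1,e^{j-n})},
\end{multline}
whenever the series converge. Put $Y_j^x=Y_j(e^{jE}x+\cdot)$. For $f_j=Y_j^x$ the first sum in \eqref{flat} equals $e^{Hn}(X(x+e^{-nE}z)-X(x))$. The second equals $\ip{G_n(x)}{z'}$, where
\[
G_n(x)=\sum_{j\le n}e^{-\theta(n-j)}\xi_j(x),\qquad\xi_j(x)=\nabla'Y_j^x(0).
\]
We call $G_n(x)$ the {\it slope} of $X$ at $x$ and scale $n$.

\section{The slope process}

Here we fix $x$ and drop it from the notation. Since $G_n=e^{-\theta}G_{n-1}+\xi_n$, the slopes form a stationary Ornstein--Uhlenbeck process on $V_1$, observed at integer times. It is reversible for $\pi=N(0,I_k/(2\theta))$. Its transition operator $P$ is compact and positive on $L^2(\pi)$, with eigenvalues $e^{-l\theta}$, $l\ge0$, and Hermite polynomials as eigenfunctions. We estimate from both sides the cost of keeping the slope away from zero. Put
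\[
\lambda_1=\theta,\qquad\lambda_2=2\theta/M,\qquad\lambda_k=\theta^{k/2}\quad(k\ge3).
\]

\begin{lemma}\label{visits}
Let $\mathcal N=\{1\le n\le N:|G_n|\le1\}$. For every $s>0$ there is $\Lambda=\Lambda(\theta,s)\in(0,\theta]$ such that
\[
\Exp\, e^{-s\#\mathcal N}\le e^{-\Lambda(N-1)}\quad\text{for all $N\ge1$.}
\]
For fixed $s$, the quantity $\liminf_{\theta\to0}\Lambda/\lambda_k$ is at least one if $k\le2$, and is positive if $k\ge3$.
\end{lemma}

\begin{proof}
Let $\mathbb B$ be the unit ball of $V_1$, let $\gamma=1-e^{-s}$, and let $S$ be multiplication by $(1-\gamma\one_{\mathbb B})^{1/2}$. The expectation equals $\ip{S1}{(SPS)^{N-1}S1}$ in $L^2(\pi)$, and $SPS$ has the same operator norm as $P^{1/2}S^2P^{1/2}$. By the Cauchy--Schwarz inequality,
\[
0\le P^{1/2}S^2P^{1/2}\le P-\gamma\,w\otimes w,\qquad w=\pi(\mathbb B)^{-1/2}P^{1/2}\one_{\mathbb B}.
\]
So the expectation is at most $\mu^{N-1}$, where $\mu\le1$ is the largest eigenvalue of $P-\gamma\,w\otimes w$.

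If $\mu\le e^{-\theta}$ we take $\Lambda=\theta$. Otherwise let $f\ne0$ satisfy $(P-\mu)f=\gamma\ip wf w$. If $\ip wf=0$, then $f$ is constant, which contradicts $\ip w1>0$. Hence $\ip wf\neq0$, and pairing the equation with $1$ gives $\mu<1$. It follows that
\begin{equation}\label{secular}
1=\gamma\ip w{(P-\mu)^{-1}w}.
\end{equation}

The radial functions in $L^2(\pi)$ have an orthonormal basis $(e_m)_{m\ge0}$ with $Pe_m=e^{-2m\theta}e_m$. In the variable $t=\sqrt{2\theta}\,v$, the function $e_m(v)$ is a multiple of
\[
e^{|t|^2/2}(-\Delta)^me^{-|t|^2/2}=e^{|t|^2/2}\,\Exp\bigl[|Z|^{2m}\cos\ip tZ\bigr],\qquad Z\sim N(0,I_k).
\]
Thus $|e_m|\le e^\theta|e_m(0)|$ on $\mathbb B$. By Mehler's formula at the origin, the numbers $c_m=e_m(0)^2$ satisfy $\sum_mc_mz^m=(1-z)^{-k/2}$. Now $\ip w1^2=\pi(\mathbb B)$ and $\ip w{e_m}^2\le e^{2\theta-2m\theta}c_m\pi(\mathbb B)$. Expanding \eqref{secular} and using $\mu>e^{-\theta}$, we get
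\[
\frac1{1-\mu}\le\frac1{\gamma\pi(\mathbb B)}+e^{2\theta}\sum_{m\ge1}\frac{c_m}{e^{(2m-1)\theta}-1}.
\]
The first term is at most $C\gamma^{-1}\theta^{-k/2}$. For $k=1$ the sum is at most $\theta^{-1}\sum_{m\ge1}c_m/(2m-1)=\theta^{-1}$, by the Taylor series of $\sqrt{1-z}$ at $z=1$. For $k=2$ we have $c_m=1$, and the sum is at most $(M/2+C)/\theta$. For $k\ge3$ we have $c_m\le Cm^{k/2-1}$, and the sum is at most $C\theta^{-k/2}$. The lemma follows with $\Lambda=1-\mu$.
\end{proof}

In the other direction we need a function by which to tilt the process.

\begin{lemma}\label{tilt}
Let $k\ge2$ and let $\theta$ be small. There are a Borel function $h:V_1\to[0,\infty)$ and a number $\lambda_*>0$ such that
\begin{enumerate}
\item[(a)] $h(v)=0$ for $|v|\le M^2$, $h(v)\ge1/2$ for $|v|\ge M^8$, and $h(v)\le CM$ for $|v|\le2\theta^{-3}$;
\item[(b)] $\Exp\bigl[h(e^{-\theta}v+\xi_1);|\xi_1|\le M\bigr]\ge e^{-\lambda_*}h(v)$ for all $v$;
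\item[(c)] $\lambda_*\le(1+o(1))\lambda_2$ if $k=2$, and $\lambda_*\le CM^{2k}\lambda_k$ if $k\ge3$.
\end{enumerate}
\end{lemma}

\begin{proof}
We shall take $h=\max(f,0)$, so that (b) needs checking only where $f(v)>0$. Note that $\Prob(|\xi_1|>M)\le Ce^{-cM^2}\le\theta^d=o(\lambda_k)$.

\underline{Case $k=2$.} Let $\rho=\theta^{-1/2}/M$ and
\[
f(v)=\log(|v|/M^3)+M^{-1}\log(1+|v|^2/\rho^2).
\]
Then (a) holds, and $f(e^{-\theta}v)\ge f(v)-\theta(1+2/M)$. Both terms of $f$ are subharmonic. The Laplacian of the second is $4M^{-1}\rho^2(\rho^2+|v|^2)^{-2}$, which is at least $cM\theta$ for $|v|\le2\rho$. The law of $\xi_1$ given $|\xi_1|\le M$ is rotation invariant, with second moment at least $c$. Taking circular means gives
\[
\Exp\bigl[f(e^{-\theta}v+\xi_1)\,\big|\,|\xi_1|\le M\bigr]\ge f(v)-\theta(1+2/M)+cM\theta\,\one_{\{|v|\le\rho\}}.
\]
For $|v|\le\rho$ the right side is at least $f(v)$. For $|v|>\rho$ we have $f(v)\ge M/2-4\log M$, so it is at least $(1-(2+o(1))\theta/M)f(v)$. This gives (b) and (c).

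\underline{Case $k\ge3$.} Let $T=\lceil1/\theta\rceil$ and
\[
V=\one_{\{|v|\le M^2\}}+\theta\one_{\{|v|\le M^8\}},\qquad f=1-\sum_{t=0}^{T-1}P^tV .
\]
Then $f\le1$, and $f\le0$ for $|v|\le M^2$. For $1\le t\le T$ the law $P^t(v,\cdot)$ is Gaussian, with mean $e^{-\theta t}v$ and coordinate variance between $ct$ and $t$. For $|v|\ge M^8$ we therefore have
\[
1-f(v)\le CM^{2k}\sum_{t\ge1}t^{-k/2}e^{-cM^{16}/t}+C\theta M^{8k}\le CM^{16-6k}+C\theta M^{8k}\le\tfrac12 .
\]
This proves (a). Next, $Pf=f+V-P^TV$ and $P^TV\le CM^{2k}\theta^{k/2}$. So the left side of (b) is at least $f(v)+V(v)-\delta$, where $\delta=CM^{2k}\theta^{k/2}\le\theta$. This is at least $f(v)$ for $|v|\le M^8$, and at least $(1-2\delta)f(v)$ otherwise.
\end{proof}

\section{Enclosed points}

We now prove the upper bound, which holds for every $H\in(0,1)$. It rests on the fact that a scale with small slope has a fixed chance of cutting a point off.

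\begin{defi}
A point $x$ is {\it enclosed at scale} $n\in\zz$ if $X(y)\le X(x)-e^{-Hn}$ for all $y$ with $\tau(y-x)=e^{-n}$.
\end{defi}

Let $p_N$ be the probability that $x$ is enclosed at none of $N$ given consecutive scales. By \eqref{scaling} and stationarity of the increments, it depends neither on $x$ nor on the first scale.

\begin{prop}\label{enclose}
There is $\lambda^-=\lambda^-(H)>0$ such that $p_N\le Ce^{-\lambda^-N}$ for all $N$. As $\theta\to0$,
\begin{equation}\label{lminus}
\lambda^-\ge(1-o(1))\lambda_k\quad(k\le2),\qquad\lambda^-\ge c\lambda_k\quad(k\ge3).
\end{equation}
\end{prop}

\begin{proof}
Take $x=0$ and the scales $1,\dots,N$. Let $\zeta_j$ be the integral of $Y_j$ over the shell $\{|\tau-1|\le1/10\}$, normalized to have variance one, and let $\chi(y)=\Exp[Y_j(y)\zeta_j]$. Then $\chi\ge c$ on $\{\tau=1\}$, and $\chi$ vanishes outside $\{|\tau-1|\le1/5\}$. Gaussian regression gives
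\[
Y_j=\zeta_j\chi-\sigma^{-2}\ip{\xi_j}{\nabla'K}+Y_j^\circ,
\]
where $\zeta_j$, $\xi_j$ and $Y_j^\circ$ are independent. By Lemma \ref{tails}, $T_j=\|Y_j^\circ\|$ has a Gaussian tail. If $\tau(z)=1$, then $\chi(e^{(j-n)E}z)=0$ for $j\ne n$. Applying \eqref{flat} to $f_j=Y_j-\zeta_j\chi$, we find for such $z$ that
\begin{equation}\label{bump}
e^{Hn}X(e^{-nE}z)\le\zeta_n\chi(z)+|G_n|+CU_n,\qquad U_n=\sum_je^{-b|j-n|}(T_j+|\xi_j|).
\end{equation}

Let $\mathcal N$ be as in Lemma \ref{visits}. We claim that for some $C_0$, depending only on $E,g,H_0$, and all $m\ge1$,
\begin{equation}\label{moderate}
\Prob\Bigl(\#\mathcal N=m,\ \sum_{n\in\mathcal N}U_n>C_0m\Bigr)\le3e^{-m}.
\end{equation}
We split the sum into three parts. The terms $|\xi_j|$ with $j>n$ contribute $\sum_jw_j|\xi_j|$, where $w_j=\sum_{n\in\mathcal N,\,n<j}e^{-b(j-n)}$. The weight $w_j$ is determined by $(\xi_i)_{i<j}$, and we have $w_j\le C_1$ and $\sum_jw_j\le C_1\#\mathcal N$. Choose $C_2$ with $\Exp e^{w|\xi_1|}\le e^{C_2w}$ for $0\le w\le C_1$. Successive conditioning and Fatou's lemma give $\Exp\exp(\sum_jw_j(|\xi_j|-C_2))\le1$. So the probability that $\#\mathcal N=m$ and this part exceeds $(C_1C_2+1)m$ is at most $e^{-m}$.

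The terms $T_j$ are treated in the same way after conditioning on $(\xi_j)$, of which they are independent.

For the remaining terms put $\xi_i^*=G_i-e^{-\theta}G_{i+1}$. By reversibility, $\xi_i^*$ has the law of $\xi_1$ and is independent of $(G_l)_{l>i}$. For $n\in\mathcal N$ and $j\le n$ we have $|\xi_j|\le|G_j|+|G_{j-1}|\le2+2\sum_{i=j-1}^{n-1}|\xi_i^*|$, whence
\[
\sum_{j\le n}e^{-b(n-j)}|\xi_j|\le C+C\sum_{i<n}e^{-b(n-i)}|\xi_i^*|.
\]
The first argument, run backwards in time, completes the proof of \eqref{moderate}.

If $\#\mathcal N=m$ and $\sum_{n\in\mathcal N}U_n\le C_0m$, then $U_n\le2C_0$ for at least $m/2$ scales $n\in\mathcal N$. By \eqref{bump}, the origin is enclosed at such a scale as soon as $\zeta_n\le-C$. The $\zeta_n$ are independent of each other, of $\mathcal N$ and of $(U_n)$. Hence for some $c_0>0$, depending only on $E,g,H_0$, and all real $m,s>0$,
\[
p_N\le\Prob(\#\mathcal N<m)+Ce^{-c_0m}\le e^{sm-\Lambda(\theta,s)(N-1)}+Ce^{-c_0m}.
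\]
Choosing $m=\Lambda N/(s+c_0)$, we obtain the bound with
\[
\lambda^-=\sup_{s>0}\frac{c_0\,\Lambda(\theta,s)}{s+c_0}.
\]
Finally \eqref{lminus} follows from Lemma \ref{visits}. For $k\le2$ we let first $\theta\to0$ and then $s\to0$, and for $k\ge3$ we take $s=1$.
\end{proof}

\begin{theorem}\label{upper}
Let $0<H<1$ and $u\in\rr$. Almost surely, every connected component $\mathcal C$ of $\{X\ge u\}$ with more than one point is compact, and
\[
\dimB\bigl(\mathcal C\cap\{X=u\}\bigr)\le q-H-\lambda^-.
\]
\end{theorem}

\begin{proof}
Since $p_N\to0$, the origin is almost surely enclosed along a sequence of scales tending to $-\infty$, and along one tending to $+\infty$. The first sequence shows that $\mathcal C$ is compact. The second shows that $0\notin\mathcal C$ if $u=0$. So for every $u$ the set $\mathcal C\cap\{X=u\}$ lies in some shell $A=\{r\le\tau\le1/r\}$ with $r>0$ rational. Fix $r$, an integer $m$ with $e^{-m}\le r/4$, and $\delta\in(0,1)$. It is enough to treat the components of diameter greater than $2e^{-m}$.

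Take an $e^{-N}$-net of $A$ with at most $C_*e^{qN}$ points. Let $x$ be a net point within distance $e^{-N}$ of a point of $\mathcal C\cap\{X=u\}$, with $N$ large. By \eqref{modulus}, $|X(x)-u|\le Ne^{-HN}$. For $m<n\le(1-\delta)N$ the connected set $\mathcal C$ meets the sphere of radius $e^{-n}$ about $x$, at a point where $X\ge u>X(x)-e^{-Hn}$. So $x$ is enclosed at none of these scales.

Fix $j$ with $e^jr\ge1$. By \eqref{series}, the restriction of $X+e^{-Hj}Y_j(0)$ to $\{\tau\ge r/2\}$ is independent of $Y_j(0)$. This restriction decides whether $x$ is enclosed at the scales in question. Conditioning on it, we see that a given net point has both properties with probability at most $C_*Ne^{-HN}e^{-(1-\delta)\lambda^-N}$. By Markov's inequality and the Borel--Cantelli lemma, the number of such points is eventually at most $e^{(q-H-(1-\delta)\lambda^-+\delta)N}$. Let $\delta\to0$.
\end{proof}

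\section{Two-sided points}

In this section $k\ge2$ and $\theta$ is small. With $\lambda_*$ as in Lemma \ref{tilt}, put $\lambda^+=\lambda_*+3\theta^d$. Then
\begin{equation}\label{lplus}
\lambda^+\le(1+o(1))\lambda_2\quad(k=2),\qquad\lambda^+\le CM^{2k}\lambda_k\quad(k\ge3).
\end{equation}
In particular $\beta:=H+\lambda^+<1$. We start from a nearly linear function with a large slope and add the fine scales to it.

\begin{defi}
A smooth function $f$ on $B(10)$ is {\it steep with slope} $v\in V_1$ if $M^9\le|v|\le\theta^{-3}$ and the function $\tilde f(z)=f(z)-\ip v{z'}$ satisfies $\|\tilde f\|_{10}\le M^{3/2}$.
\end{defi}

\begin{defi}
Let $F$ be continuous on $B(10)$, and let $v,z_0\in V_1$ with $|z_0|=3$ and $\ip v{z_0}=0$. A point $y$ is {\it two-sided} for $(F,v,z_0)$ if $F(y)=0$ and there is a continuous path $\gamma:[-1,1]\to B(z_0,1)$ such that
\[
\gamma(0)=y,\qquad tF(\gamma(t))>0\ \text{ for $t\ne0$},\qquad\pm\ip v{\gamma(\pm1)'}\ge|v|/4 .
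\]
\end{defi}

\begin{prop}\label{local}
Let $f$ be nonrandom and steep with slope $v$, let $z_0$ be as above, and put
\[
F(z)=f(z)+\sum_{j\ge1}e^{-Hj}Y_j(e^{jE}z).
\]
There is a random compact set $\Sigma$ of two-sided points for $(F,v,z_0)$, determined by the restrictions of the fields $Y_j(e^{jE}\cdot)$, $j\ge1$, to $B(z_0,1)$, such that
\[
\Prob\bigl(\dimH\Sigma\ge q-H-\lambda^+\bigr)\ge M^{-3}.
\]
\end{prop}

\begin{proof}
\underline{Step 1: the set $\Sigma$.} Let $\Sigma_0=\{y\in B(z_0,1/2):|f(y)|\le1\}$. For $y\in\Sigma_0$ write $\eta_n=Y_n^y(0)$, $\xi_n=\xi_n(y)$ and
\[
Y_n^y=\eta_nK/K(0)-\sigma^{-2}\ip{\xi_n}{\nabla'K}+R_n^y .
\]
Here $\eta_n$, $\xi_n$ and $R_n^y$ are independent, and $R_n^y=Y_n^y$ outside $B(1/10)$. We follow the rescaled value and slope at $y$ by setting
\begin{align*}
Z_0&=f(y),& Z_n&=e^HZ_{n-1}+\eta_n,\\
\Gamma_0&=\nabla'f(y),&\Gamma_n&=e^{-\theta}\Gamma_{n-1}+\xi_n .
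\end{align*}
Let $\Sigma_N$ be the set of $y\in\Sigma_0$ such that
\begin{equation}\label{good}
|Z_n|\le M,\qquad|\Gamma_n|\ge M^2,\qquad|\xi_n|\le M,\qquad\|R_n^y\|_{e^n/2}\le M
\end{equation}
for $1\le n\le N$. Put $\Sigma=\bigcap_N\Sigma_N$. These sets are compact and depend only on the stated restrictions.

\underline{Step 2: the points of $\Sigma$ are two-sided.} Let $y\in\Sigma$. Then $F(y)=\lim e^{-Hn}Z_n=0$. By \eqref{good} we have $|\eta_j|\le CM$, and hence $\|Y_j^y\|_{e^j/2}\le CM$, for all $j\ge1$. Apply \eqref{flat} with $f_j=Y_j^y$ for $j\ge1$, $f_0=\tilde f(y+\cdot)$, and $f_j=0$ for $j<0$. Adding the linear part of $f$, we get
\begin{equation}\label{cone}
\bigl|e^{Hn}F(y+e^{-n}z)-\ip{\Gamma_n}z\bigr|\le CM^{3/2}
\end{equation}
for $n\ge0$ and $z\in V_1$ with $|z|\le1/2$. The unit vectors $v_n=\Gamma_n/|\Gamma_n|$ satisfy $|v_{n+1}-v_n|\le2/M$. Hence $\ip{\Gamma_n}z\ge M^2/8$ on the segment from $v_n/2$ to $v_{n+1}/(2e)$. By \eqref{cone}, $F$ is positive on the polygonal line through the points $y+e^{-n}v_n/2$, $n\ge0$. Likewise it is negative on the line through the points $y-e^{-n}v_n/2$. Together with $y$, these two lines form a path $\gamma$ in $B(z_0,1)$. Its endpoints $y\pm v_0/2$ have the required position, because $|\ip v{y'}|$ and $|\Gamma_0-v|$ are at most $CM^{3/2}$.

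\underline{Step 3: a martingale.} Let $\varphi$ be the density of $\sum_{j\ge1}e^{-Hj}\eta_j$, a centered Gaussian variable of variance $K(0)/(e^{2H}-1)$. Conditioning on $\eta_1$ gives $e^H\Exp\varphi(e^Hz+\eta_1)=\varphi(z)$. If the law of $e^Hz+\eta_1$ is weighted by $\varphi$ and normalized, it becomes Gaussian with mean $e^{-H}z$ and variance at most $K(0)$. For $|z|\le M$ this law gives mass at least $1-\theta^d$ to $[-M,M]$. With $h$ from Lemma \ref{tilt}, put
\begin{align*}
\Phi(z,w)&=\varphi(z)\one_{\{|z|\le M\}}h(w),\\
\Psi(z,w)&=\Exp\bigl[\Phi(e^Hz+\eta_1,e^{-\theta}w+\xi_1);|\xi_1|\le M\bigr].
\end{align*}
As $\eta_1$ and $\xi_1$ are independent,
\begin{equation}\label{sub}
\Psi\ge(1-\theta^d)e^{-H-\lambda_*}\Phi .
\end{equation}
Let $\alpha(t)=\Prob(\|R_1^y\|_t\le M)$. This decreases in $t$, and by Lemma \ref{tails}
\begin{equation}\label{alpha}
\alpha(\infty)\ge1-\theta^d,\qquad\alpha(t)\le\alpha(\infty)+C/t\quad(t\ge1/3).
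\end{equation}
Define $D_0(y)=1$ and $D_n(y)=D_{n-1}(y)w_n(y)$, where
\[
w_n(y)=\frac{\Phi(Z_n,\Gamma_n)\one_{\{|\xi_n|\le M\}}}{\Psi(Z_{n-1},\Gamma_{n-1})}\cdot\frac{\one_{\{\|R_n^y\|_{e^n/2}\le M\}}}{\alpha(e^n/2)}
\]
if $D_{n-1}(y)>0$, and $w_n(y)=0$ otherwise. Since $\Phi(Z_0,\Gamma_0)\ge c$, the denominators are positive by \eqref{sub}. Thus $D_n(y)$ is a martingale of mean one for $\mathcal F_n=\sigma(Y_1,\dots,Y_n)$, and it vanishes unless $y\in\Sigma_n$. On $\Sigma_n$ we have $|\Gamma_n|\le|\Gamma_0|+M/(1-e^{-\theta})\le2\theta^{-3}$. By \eqref{sub}, \eqref{alpha} and Lemma \ref{tilt}(a),
\begin{equation}\label{size}
D_n(y)\le e^{\beta n}\frac{\Phi(Z_n,\Gamma_n)}{\Phi(Z_0,\Gamma_0)}\le CMe^{\beta n}\quad\text{on $\Sigma_n$.}
\end{equation}

Let $y,\bar y\in\Sigma_0$ be at distance $r\in(0,1]$, and put $m=\lfloor\log(1/r)\rfloor$. For $n>m$, replace the radius $e^n/2$ in the last indicator of $w_n$ by $t=e^nr/3\ge1/3$. This can only increase $w_n(y)$ and $w_n(\bar y)$. Given $\mathcal F_{n-1}$, the increased variables depend on $Y_n$ in two balls at distance at least $t$, so they are independent. Therefore
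\[
\Exp[w_n(y)w_n(\bar y)\mid\mathcal F_{n-1}]\le\bigl(\alpha(t)/\alpha(\infty)\bigr)^2\le1+Ce^{m-n}.
\]
The product of these bounds over $n>m$ is at most $C$. Using \eqref{size} for one factor at time $\min(m,n)$, and the mean of the other, we conclude that
\begin{equation}\label{twopoint}
\Exp[D_n(y)D_n(\bar y)]\le CM\,\tau(y-\bar y)^{-\beta}\quad\text{for all $n$.}
\end{equation}

\underline{Step 4: the dimension.} In the direction $v/|v|$ the derivative of $f$ lies between $|v|/2$ and $2|v|$. So every line in this direction meets $\Sigma_0$ in length at most $4/|v|$. The lines through the points $z\in B(z_0,1/4)$ with $\ip v{z'}=0$ meet it in length at least $1/|v|$. Hence the normalized Lebesgue measure $\nu$ on $\Sigma_0$ satisfies
\[
\nu(B(y,r))\le Cr^{q-1}\min(1,|v|r).
\]
Since $\beta<1\le q-1$, it follows that $\iint\tau(y-\bar y)^{-\beta}\nu(dy)\nu(d\bar y)\le C\log|v|\le CM$.

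Let $\mu_n=D_n\nu$. By \eqref{twopoint}, the integrals of a continuous function against $\mu_n$ form an $L^2$-bounded martingale. So $\mu_n$ almost surely converges weakly to a measure $\mu$. It is carried by $\Sigma$, and $\Exp\mu(\Sigma)=1$ and $\Exp\mu(\Sigma)^2\le CM^2$. By the Cauchy--Schwarz inequality, $\Prob(\mu\ne0)\ge cM^{-2}\ge M^{-3}$. For $0<s<q-\beta$, lower semicontinuity and Fatou's lemma give
\[
\Exp\iint\frac{\mu(dy)\mu(d\bar y)}{\tau(y-\bar y)^s}\le CM\iint\frac{\nu(dy)\nu(d\bar y)}{\tau(y-\bar y)^{s+\beta}}<\infty .
\]
A set that carries a nonzero measure of finite $s$-energy has Hausdorff dimension at least $s$; see \cite{MP}, Chapter 4. Thus $\dimH\Sigma\ge q-\beta$ almost surely on $\{\mu\ne0\}$.
\end{proof}

\section{Islands and contours}

Proposition \ref{local} holds only with positive probability. To reach every island and every contour, we look at the places where they meet a fixed line parallel to $V_1$. At resolution $e^{-N}$ such a line carries only about $e^{\theta N}$ points of the level set. This is so few that the construction succeeds near all of them.

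\begin{lemma}\label{line}
Let $k\ge2$ and let $\theta$ be small, depending only on $E$ and $g$. Let $u\in\rr$, and let $I\subset\rd\setminus\{0\}$ be a compact segment parallel to a unit vector $w\in V_1$. Almost surely the following holds for every $y\in I$ with $X(y)=u$. There are arbitrarily large $n$, and points $x\in I$ with $|x-y|\le e^{-2n}$, such that
\[
F(z)=e^{Hn}\bigl(X(x+e^{-nE}z)-u\bigr)\quad\text{and}\quad v=G_n(x)
\]
have these properties:
\begin{enumerate}
\item[(a)] $|\ip vw|\ge M^9$, and $|F(z)-\ip v{z'}|<M^2$ on $B(10)$;
\item[(b)] for some $z_0\in V_1$ with $|z_0|=3$ and $\ip v{z_0}=0$, there are sets $\Sigma^\pm$ of two-sided points for $(F,v,\pm z_0)$ with $\dimH\Sigma^\pm\ge q-H-\lambda^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x\in I$, and an integer $m$ such that $I$ misses $B(10e^{-m})$. For $n\ge m$ let $\mathcal G_n$ be generated by the fields $Y_j$ with $j\le n$, together with the values $Y_j(e^{jE}y)$ for which $j>n$ and either $y=x$ or $\tau(y-x)\ge10e^{-n}$. This is a filtration, and $X(x)$ and all the $Y_j(0)$ are $\mathcal G_m$-measurable. By \eqref{series}, the function $F$ at scale $n$ can be written as
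\begin{equation}\label{split}
F(z)=f_n(z)+\sum_{j\ge1}e^{-Hj}Y_{n+j}^x(e^{jE}z),
\end{equation}
where $f_n$ is smooth and $\mathcal G_n$-measurable. The restrictions to $\{2\le\tau(z)\le4\}$ of the terms of the sum are independent of $\mathcal G_n$.

Suppose that $f_n$ is steep with slope $G_n(x)$. Choose $z_0$ as a measurable function of $G_n(x)$, and apply Proposition \ref{local} at $z_0$ and at $-z_0$, conditionally on $\mathcal G_n$. Call $n$ {\it successful} if both resulting sets have dimension at least $q-H-\lambda^+$. The two sets are conditionally independent, so this has conditional probability at least $M^{-6}$.

Call $n$ {\it favorable} if $|\ip{G_n(x)}w|\ge M^9$ and, in addition, either $n$ is successful or $f_n$ is not steep with slope $G_n(x)$. Let $L=\lceil M^{19}\rceil$. The event that $n$ is favorable belongs to $\mathcal G_{n+L}$. The variables $\xi_j(x)$ with $j>n-L$ are independent of $\mathcal G_{n-L}$. So, given $\mathcal G_{n-L}$, the variable $\ip{G_n(x)}w$ is Gaussian with variance at least $cL$. Hence for $n\ge m+L$,
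\[
\Prob(n\text{ is favorable}\mid\mathcal G_{n-L})\ge p:=M^{-6}/2 .
\]
For large $N$ let $\mathcal J$ be the set of multiples of $2L$ in $[N/4,N/2]$, and let $J=\#\mathcal J$. Then $pJ\ge M^{-26}N$. Comparison with a binomial variable gives
\begin{equation}\label{fav}
\Prob(\text{at most $pJ/2$ scales in $\mathcal J$ are favorable}\mid\mathcal G_m)\le e^{-pJ/8}.
\end{equation}

Next put $T_j=\|Y_j^x\|$, and call $n$ {\it regular} if $T_j\le M(1+|j-n|)$ for all $j\ge1$. By Lemma \ref{tails}, outside an event of probability $e^{-N}$ we have $T_j\le j$ for all $j>N$. In that case the number of irregular scales in $\mathcal J$ is at most $\sum_{j=1}^NT_j\one_{\{T_j>M\}}$. The terms are independent, and $\Exp\exp(T_j\one_{\{T_j>M\}})\le1+\theta$. Therefore
\begin{equation}\label{irr}
\Prob(\text{more than $pJ/2$ scales in $\mathcal J$ are irregular})\le e^{\theta N-pJ/2}+e^{-N}.
\end{equation}

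Let $A_N(x)$ be the event $|X(x)-u|\le Ne^{-HN}$. It belongs to $\mathcal G_m$. Its conditional probability given $(Y_j)_{j\ne0}$ is at most $C_*Ne^{-HN}$, because the variance of $Y_0(x)-Y_0(0)$ is bounded below on $I$. The event in \eqref{irr} depends only on $(Y_j)_{j\ge1}$. Since $\theta=e^{-M}$ is much smaller than $M^{-26}$, \eqref{fav} and \eqref{irr} yield
\[
\Prob\bigl(A_N(x),\text{ no $n\in\mathcal J$ is both favorable and regular}\bigr)\le C_*Ne^{-(H+2\theta)N}.
\]
Take an $e^{-N}$-net of $I$ with at most $C_*e^N$ points. As $H+2\theta>1$, the Borel--Cantelli lemma applies. Together with \eqref{modulus} it shows that almost surely, for all large $N$, every $y\in I$ with $X(y)=u$ is within $e^{-N}$ of a point $x\in I$ such that $A_N(x)$ holds and some $n\in\mathcal J$ is favorable and regular.

It remains to check (a) and (b) for this $x$ and $n$. By regularity and Lemma \ref{taylor}, the sum in \eqref{split} is bounded by $CM$ on $B(10)$. Since $|F(0)|\le Ne^{-HN/2}$, we get $|f_n(0)|\le CM$. The same lemma and the definition of $G_n$ give
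\begin{align*}
\|f_n-\ip{G_n(x)}{\cdot}\|_{10}&\le|f_n(0)|+C\sum_{j\le n}e^{-b(n-j)}\|Y_j^x\|_{10},\\
|G_n(x)|&\le C\sum_{j\le n}e^{-\theta(n-j)}\|Y_j^x\|_{10}.
\end{align*}
For $j\le0$ we have $\|Y_j^x\|_{10}\le C_*\|Y_j\|$, so the total contribution of these terms tends to zero as $n\to\infty$, uniformly in $x\in I$. By regularity, the two right sides are then at most $CM$ and $CM\theta^{-2}$ for large $N$. As $n$ is favorable, this proves (a) and shows that $f_n$ is steep with slope $G_n(x)$. Hence $n$ is successful, which is (b).
\end{proof}

We can now prove the main theorem. For $k=1$ we set $\lambda^+=\theta$.

\begin{theorem}\label{main}
Let $X$ be the Gaussian OSSRF of Definition \ref{field}. There is $H_1<1$, depending only on $E$ and $g$, such that for $H_1<H<1$ and each $u\in\rr$ the following holds almost surely.
\begin{enumerate}
\item[(a)] The boundary $Z$ of every island at level $u$ satisfies
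\begin{equation}\label{bounds}
q-H-\lambda^+\le\dimH Z\le\dimB Z\le q-H-\lambda^-.
\end{equation}
\item[(b)] If $d=k=2$, then \eqref{bounds} holds for every closed connected set $Z\subset\{X=u\}$ with more than one point, and in particular for every contour.
\end{enumerate}
The numbers $\lambda^\pm$ are nonrandom and do not depend on $u$. As $\theta=1-H\to0$,
\[
\lambda^\pm=\begin{cases}(1+o(1))\,\theta&\text{if $k=1$,}\\ (2+o(1))\,\theta/\log(1/\theta)&\text{if $k=2$,}\\ \theta^{k/2+o(1)}&\text{if $k\ge3$.}\end{cases}
\]
The upper bound in \eqref{bounds} holds, with $\lambda^->0$, for all $0<H<1$.
\end{theorem}

\begin{proof}
In both cases $Z$ lies in a set $\mathcal C\cap\{X=u\}$ as in Theorem \ref{upper}. This gives the upper bound and shows that islands are bounded.

(a) Let $U$ be an island. If $k=1$, the projection along $V_1$ is Lipschitz for $\tau$ and maps $\partial U$ onto a subset of $\{0\}\times\rr^{d-1}$ with nonempty interior. Hence $\dimH\partial U\ge q-1=q-H-\theta$.

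Let $k\ge2$. Almost surely, Lemma \ref{line} holds for all segments that have rational endpoints, avoid the origin and are parallel to one of the first two coordinate axes. Let $w$ be the first coordinate vector, and take a rational point $x_0\in U$ that is not on the line $\rr w$. Let $y$ be the first point of the ray $x_0+tw$, $t>0$, that is outside $U$. Then $X(y)=u$. Apply the lemma at $y$ with $n$ large, and let $\tilde U=e^{nE}(U-x)$, a component of $\{F>0\}$. Since $[x_0,y)\subset U$, we have $-w\in\tilde U$. By part (a) of the lemma, $-w$ lies in the convex set $\{z\in B(10):\ip v{z'}\ge M^2\}$, and $F$ is positive on this set. So the set is contained in $\tilde U$. It contains the endpoint $\gamma(1)$ of the path through any point of $\Sigma^+$. Thus $\gamma((0,1])\subset\tilde U$ and $\gamma(0)\in\partial\tilde U$. We conclude that $\Sigma^+\subset\partial\tilde U$, which gives the lower bound.

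(b) One of the coordinate projections of $Z$ is a nondegenerate interval. So $Z$ meets one of the above segments, at a point $y$ say. Apply the lemma at $y$ with $n$ so large that $\tilde Z=e^n(Z-x)$ is not contained in $B(4)$. The point $z_*=e^n(y-x)\in\tilde Z$ satisfies $|z_*|\le1$ and $|\ip v{z_*}|<M^2$.

Take any $y^+\in\Sigma^+$ and $y^-\in\Sigma^-$, with paths $\gamma^+$ and $\gamma^-$. Join $\gamma^+(1)$ to $\gamma^-(1)$, and $\gamma^-(-1)$ to $\gamma^+(-1)$, by straight segments. This gives a closed curve in $B(4)$ on which $F$ vanishes only at $y^+$ and $y^-$. Its four arcs lie, in cyclic order, in the four half planes
\[
\{z:\ip{z-z_*}{a}>0\},\qquad a=z_0,\ v,\ -z_0,\ -v .
\]
Hence it winds once around $z_*$, and the connected set $\tilde Z$ must meet it. So $\tilde Z$ contains $y^+$ or $y^-$. Since the pair was arbitrary, $\tilde Z$ contains all of $\Sigma^+$ or all of $\Sigma^-$. This gives the lower bound.

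Finally, islands exist almost surely, because Proposition \ref{enclose} applied to $-X$ shows that $X$ is unbounded above. Thus $\lambda^-\le\lambda^+$, and the asymptotic formulas follow from \eqref{lminus} and \eqref{lplus}.
\end{proof}

\begin{cor}\label{levy}
Let $X$ be the L\'evy fractional Brownian field on $\rr^2$ and let $u\in\rr$. Almost surely there are contours at level $u$, and the Hausdorff and upper box dimensions of each of them are given by \eqref{answer}, with a nonrandom bound on the error term. In particular, for all $H$ close enough to one, almost surely every contour has Hausdorff dimension greater than $(3-H)/2$.
\end{cor}

\begin{proof}
Contours exist because the boundary of a nonempty bounded open set in the plane contains a nondegenerate continuum. By Remark \ref{class}, Theorem \ref{main}(b) applies with $q=2$. For small $\theta$ we have $2-H-\lambda^+>1+\theta/2=(3-H)/2$.
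\end{proof}

\begin{remark}
The corollary also excludes the value $(10-3H)/7=1+3\theta/7$ of \cite{IK}. If the scaling relation $D=2-x_l-H/2$ of \cite{KH} is correct, then $x_l=1/2-\theta/2+o(\theta)$, so $x_l$ does depend on $H$. The ratio $(D-1)/\theta$ tends to one only at a logarithmic rate, which may explain why \eqref{KH} fits simulations well.
\end{remark}

\begin{remark}
For the two-parameter Brownian sheet, the level sets have dimension $3/2$, and the boundary of every island has dimension $\frac14\bigl(1+\sqrt{13+4\sqrt5}\bigr)\approx1.421$ by \cite{DM}. Theorem \ref{upper} shows that a strict gap of this kind is present for all the fields of Definition \ref{field}. Unlike \cite{DM}, we determine its size only asymptotically, and the threshold $H_1$ given by our proof is very close to one. For a fixed $H$ it remains open whether all contours have the same dimension, and what that dimension is.
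\end{remark}

\end{document}
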